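# Fingers and leaks: forced mean curvature flow in isotropic random media in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge3$ we construct a smooth, positive, isotropic random forcing with finite range of dependence for which forced mean curvature flow does not homogenize, even in measure along a subsequence. This answers a question of Feldman. In contrast, we prove that in a field of Poisson obstacles of any intensity the flow homogenizes for all but countably many of the driving forces that make the forcing uniformly positive. No Lions–Souganidis condition is needed.

## 1. Introduction

Let $a$ be a bounded Lipschitz stationary random field on $\mathbb R^d$, let $F\in\mathbb R$, and put $c=a+F$. We study sets moving with outward normal velocity $c(x)-H$, where $H$ is the sum of the principal curvatures, positive for balls. The level set equation is

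$$u_t=\operatorname{tr}\Big[\Big(I-\frac{Du\otimes Du}{|Du|^2}\Big)D^2u\Big]+c(x)|Du|. \tag{1}$$

For uniformly continuous $g$, put $u^\varepsilon(x,t)=\varepsilon u(x/\varepsilon,t/\varepsilon)$, where $u$ is the solution of (1) for which $u^\varepsilon(\cdot,0)=g$. When $g(x)=-x\cdot e$ with $|e|=1$, put $S_t=\{u(\cdot,t)\ge0\}$. The planar front *homogenizes* if $t^{-1}\partial S_t$ converges locally to a hyperplane as $t\to\infty$.

### Previous results

In periodic media, Lions and Souganidis [LS] proved homogenization under the condition

$$\inf\big(c^2-(d-1)|Dc|\big)>0. \tag{LS}$$

Caffarelli and Monneau [CM] showed that $\inf c>0$ suffices for $d=2$ and gave a periodic counterexample for $d\ge3$. Gao and Kim [GK] constructed head and tail speeds for positive periodic forcing.

For random media with finite range of dependence, the best known results are the following.

- Armstrong and Cardaliaguet [AC] proved homogenization under (LS).
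- Feldman [Fe] proved that planar fronts homogenize when $d=2$ and $\inf c>0$.
- Fischer and Ingmanns [FI1] treat isotropic media and allow $c$ to change sign. Assuming an "effective minimum speed", they prove for almost every $F$ a quantitative limit theorem for first arrival times in mesoscopic balls. In [FI2] they verify this assumption for sparse Poisson obstacles in $d=2$.

Let $F_*(e)$ be the infimum of those $F$ for which $\liminf_{t\to\infty}t^{-1}\inf_{x\in\partial S_t}x\cdot e>0$. Feldman [Fe, §1.2] poses the following question and lists it as open for $d\ge3$.

> Does the planar front homogenize whenever $F>F_*(e)$ and the medium is rotation invariant in law?

### New results

The answer is no.

**Theorem 1.** *Let $d\ge3$, $\bar F>0$ and $\theta\in(0,1)$. There are $v_-,\beta>0$ such that for every $v_+>v_-$ there is a random field $a\ge0$ with the following properties.*

*Its law is invariant under all isometries, it has range of dependence at most $1$, and $\mathbb P(a(0)\neq0)\le\theta$. It is smooth, with deterministic bounds on $a$ and each derivative. Almost surely, for all $F\in(0,\bar F]$ and all unit vectors $e$:*

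*(i) For every ball $B\subset\{v_-<x\cdot e<v_+\}$,*

$$\beta\le\liminf_{t\to\infty}\frac{|B\cap t^{-1}S_t|}{|B|}\le\limsup_{t\to\infty}\frac{|B\cap t^{-1}S_t|}{|B|}\le\theta .$$

*(ii) For $g(x)=-x\cdot e$, no sequence $u^{\varepsilon_k}$ with $\varepsilon_k\to0$ converges in measure on any nonempty open subset of $\mathbb R^d\times(0,\infty)$.*

Since $a\ge0$, we have $S_t\supset\{x\cdot e\le Ft\}$, so $F_*(e)\le0$. Yet by (i), $t^{-1}\partial S_t$ becomes dense in a slab. For large $F$ the same medium satisfies (LS) and homogenizes by [AC].

For the standard obstacle model the answer is essentially yes. Let $\Pi$ be a Poisson process of intensity $\lambda>0$. We call $a(x)=\Psi\big((\Pi-x)\cap\bar B_1\big)$ a *Poisson obstacle field* if:

- $\Psi$ is measurable and rotation invariant;
- $\|a\|_{W^{1,\infty}}$ is bounded uniformly over all locally finite configurations;
- adding a point never increases $\Psi$.

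Put $F_0=-\inf\Psi$.

**Theorem 2.** *Let $d\ge2$ and let $a$ be a Poisson obstacle field. There is a deterministic nondecreasing function $\bar v:(F_0,\infty)\to(0,\infty)$ such that for each $F>F_0$, almost surely, for all uniformly continuous $g$ and all $(x,t)\in\mathbb R^d\times[0,\infty)$,*

$$\max_{|y-x|\le\bar v(F)t}g(y)\le\liminf_{(x',t',\varepsilon)\to(x,t,0)}u^\varepsilon(x',t')\le\limsup_{(x',t',\varepsilon)\to(x,t,0)}u^\varepsilon(x',t')\le\max_{|y-x|\le\bar v(F+)t}g(y).$$

*In particular, for all but countably many $F>F_0$, $u^\varepsilon$ converges almost surely and locally uniformly to the solution of $\bar u_t=\bar v(F)|D\bar u|$, $\bar u(\cdot,0)=g$.*

The main example is the model of [FI1, FI2]:

$$a(x)=-\max_{p\in\Pi}\varphi(|x-p|),$$

with $\varphi\ge0$ Lipschitz and supported in $[0,1]$. Here $F_0=\max\varphi$ equals Feldman's threshold $F_*(e)$. Indeed, for $F<F_0$ there are arbitrarily large balls ahead of the front on which $c\le(F-F_0)/2$, and the front never enters a sufficiently large one.

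The field in Theorem 1 has all the properties of a Poisson obstacle field except monotonicity, so that hypothesis cannot be dropped. Theorem 2 gives no rate and does not cover sign-changing $c$. We do not know whether its countable exceptional set is empty.

### Ideas and credit

Our starting point is the mechanism by which Mitake, Mooney, Tran, Xin and Yu [MMTXY] disprove homogenization of the curvature G-equation in shear flows. A tube of radius $r$ around a line has mean curvature $(d-2)/r$, and this stops a fast part of the front from spreading sideways. The same curvature underlies the example in [CM]. Both examples are invariant along an axis, so neither is isotropic or of finite range.

We replace the line by a percolating random graph. Mean-convex thickenings of graphs are known from [LM] and [BHH]; we give an explicit one.

For Theorem 2 we show that among Poisson obstacles every long finger *leaks*: it meets a large empty region and expands there. The counting argument is in the spirit of [AKN]. Passing from expanding balls to general data is inspired by [LZ]. Isotropy and generic values of $F$ are also exploited in [FI1].

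## 2. Preliminaries

All forcings are bounded and Lipschitz, and solutions are viscosity solutions. We use the following standard facts [GGIS, BSS, Gi, CM].

Equation (1) has a unique solution for each uniformly continuous initial datum. Sub- and supersolutions are preserved by nondecreasing continuous relabelings and by half-relaxed limits. A bounded upper semicontinuous subsolution stays below a bounded lower semicontinuous supersolution if a uniformly continuous function lies between them at $t=0$.

A closed space-time set $A=(A_t)$ is a *$c$-subflow* if $1_A$ is a subsolution of (1). A relatively open set $O=(O_t)$ is a *$c$-superflow* if $1_O$ is a supersolution. If $u$ is a solution, then $\{u\ge\alpha\}$ is a subflow and $\{u>\alpha\}$ is a superflow. The comparison principle gives

$$A_0+B_r\subset O_0\ \text{ for some } r>0\quad\Longrightarrow\quad A\subset O. \tag{2}$$

A moving ball $\bar B_{R(t)}(\gamma(t))$, with $\gamma$ Lipschitz, is a subflow if $|\gamma'|+R'+(d-1)/R\le c$ on its boundary. The ball $B_{R(t)}(x)$ is a superflow if $R'\ge\sup c$. If $|c|\le\Lambda$ and $s\le1$, the *shrinking ball* of radius $\sqrt{s^2-2(d-1+\Lambda)t}$ is a subflow, and its complement is a superflow.

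For compact $S$, let $u_S$ be the solution with initial datum $-\min(\operatorname{dist}(\cdot,S),1)$, and put

$$\Phi^c_t(S)=\{u_S(\cdot,t)\ge0\}=\bigcap_{\mu>0}\{u_S(\cdot,t)>-\mu\}.$$

By (2), this is the largest subflow starting in $S$. It is monotone in $S$ and $c$, and $\Phi^c_{t+s}=\Phi^c_t\Phi^c_s$. It depends measurably on $c$, by stability of solutions.

**Lemma 3.** *Let $E=\bigcup_{s\le t}\Phi^c_s(S)$.*

*(a) If $c'=c$ on a neighborhood of $E$, then $\Phi^{c'}_s(S)=\Phi^c_s(S)$ for $s\le t$.*

*(b) If $S\cap\bar B_R(y)=\emptyset$ and $E$ meets $B_R(y)$, then $E$ meets $\partial B_R(y)$.*

*Proof.* Work on the time interval $[0,t]$. As $\mu\downarrow0$, the compact sets $\{u_S\ge-\mu\}$ decrease to $\{u_S\ge0\}$. So for small $\mu$, the solution $w=\max(u_S,-\mu)$ equals $-\mu$ outside any prescribed neighborhood of $E$.

In (a), $w$ therefore also solves the equation with forcing $c'$, and uniqueness gives the claim.

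In (b), suppose $E$ misses the sphere. For small $\mu$, resetting $w$ to $-\mu$ in $B_R(y)$ gives a solution with the same initial datum. By uniqueness, $E$ misses the ball. ∎

## 3. Proof of Theorem 1

### Step 1. A random graph with bounded geometry

Let $h=1/20$ and $\eta\in(0,h)$, and let $\Pi$ be a Poisson process of intensity $\lambda$. Call a finite set *$\eta$-generic* if any two segments with endpoints in the set and no common endpoint are at distance at least $\eta$. Points count as degenerate segments.

Since $d\ge3$, almost surely no four points of $\Pi$ are coplanar. Hence each finite subset of $\Pi$ is $\eta$-generic for all small $\eta$.

Call $p\in\Pi$ *regular* if $\Pi\cap\bar B_{3h}(p)$ is $\eta$-generic. Join any two regular points at distance at most $h$ by a straight edge, and let $\Gamma$ be the union of the edges. Then:

**(G)** Two vertices or edges of $\Gamma$ with no common endpoint are at distance at least $\eta$. Two edges at a common vertex form an angle of at least $\eta$.

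Indeed, if the first claim failed, all endpoints involved would lie within $3h$ of one of them, contradicting its regularity. For the second, let $[p,q]$ and $[p,q']$ form an acute angle $\alpha$, with $|p-q|\le|p-q'|$. Then $\eta\le\operatorname{dist}(q,[p,q'])=|p-q|\sin\alpha\le\alpha$.

Tile $\mathbb R^d$ by the cubes $\ell(z+[0,1)^d)$, $z\in\mathbb Z^d$, where $\ell=h/(2\sqrt d)$. Call $z$ *good* if its cube contains a regular point, and choose one such point $p_z$. If $z,z'$ are good neighbors, then $[p_z,p_{z'}]$ is an edge of $\Gamma$.

The bonds joining good neighbors form a $k$-dependent percolation with $k=k(d)$. By [LSS], if its marginals exceed a constant $p_0(d)<1$, it dominates Bernoulli bond percolation with the supercritical parameter $3/4$.

As $\eta\to0$, the probability that a site is good tends to $1-e^{-\lambda\ell^d}$. Also $\mathbb P(0\in\Gamma+\bar B_\eta)\to0$, because the locally finite union of all segments of length at most $h$ between points of $\Pi$ almost surely misses $0$. We fix $\lambda$ large and then $\eta$ small so that the domination holds and

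$$10/\eta\ge\bar F+1,\qquad \mathbb P(0\in\mathcal N)\le\theta,\quad\text{where }\mathcal N=\Gamma+\bar B_\eta .$$

Couple the two percolations. Let $\mathcal C$ be the infinite cluster of the Bernoulli percolation and $D$ its graph distance. By [AP, Theorem 1.1], there is $C_0=C_0(d)$ such that $\mathbb P\big(C_0|z-z'|<D(z,z')<\infty\big)$ decays exponentially in $|z-z'|$. The Borel–Cantelli lemma and the ergodic theorem give, almost surely:

- **(P1)** For each $m$ and all small $\varepsilon$, we have $D(z,z')\le C_0|z-z'|$ for all $z,z'\in\mathcal C\cap B_{m/\varepsilon}$ with $|z-z'|\ge1/(m\varepsilon)$.
- **(P2)** For every ball $B$, the density of $\mathcal C$ in $\varepsilon^{-1}B$ tends to a constant $\vartheta>0$, and the density of $\mathcal N$ tends to $\mathbb P(0\in\mathcal N)\le\theta$.

### Step 2. A mean-convex neighborhood of the graph

**Lemma 4.** *Write points of $\mathbb R^d$ as $(y,z)\in\mathbb R^{d-1}\times\mathbb R$. Let $0<\sigma\le1/4$ and $r_0=\sigma^2/16$. There is a smooth closed domain $K$, rotationally symmetric about the $z$-axis, with $H\ge1$ on $\partial K$, such that:*

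- *$K\supset\bar B_1\cup\{|y|\le r_0/2,\ z\ge0\}$;*
- *$K\setminus\bar B_1\subset\{|y|<\sigma,\ z>1/2\}$;*
- *$K$ coincides with $\{|y|\le r_0\}$ in $\{z\ge3\}$.*

*Proof.* Choose a smooth $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[0,\sigma/2]$, $\chi=0$ near $\sigma$, and $|\chi'|\le4/\sigma$. On $[r_0,\sigma]$ put

$$q(s)=s+\frac{r_0(1-r_0)\chi(s)}{s},\qquad f(s)=\sqrt{1-\sigma^2}+\int_s^\sigma\frac{q}{\sqrt{1-q^2}} .$$

We have $q(r_0)=1$ and

$$1-q(s)\ge\frac{(s-r_0)(1-s-r_0)}{s}\ge\frac{s-r_0}{2\sigma}.$$

So $f$ is well defined, and $z_0:=f(r_0)\le1+2\sqrt2\,\sigma<2$. Since $q\ge s$, we have $f\ge\sqrt{1-s^2}$. Equality holds near $\sigma$, and the inequality is strict at $r_0$.

The upward unit normal of the graph $z=f(|y|)$ has radial component $q$. Its mean curvature is therefore

$$q'+\frac{(d-2)q}{s}=d-1+r_0(1-r_0)\Big(\frac{\chi'}s+\frac{(d-3)\chi}{s^2}\Big)\ge2-\frac{8r_0}{\sigma^2}=\frac32 .$$

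Let

$$K'=\bar B_1\cup\{r_0\le|y|\le\sigma,\ 0\le z\le f(|y|)\}\cup\{|y|\le r_0,\ z\ge0\}.$$

The sphere has $H=d-1$ and the cylinder has $H=(d-2)/r_0$. So $\partial K'$ is smooth with $H\ge3/2$, except along $\{|y|=r_0,\ z=z_0\}$.

Since $1-q$ has a simple zero at $r_0$, near that set the boundary is $|y|=k(z)$ for a piecewise smooth $C^{1,1}$ function $k$. Its mean curvature is

$$\frac{d-2}{k\sqrt{1+k'^2}}-\frac{k''}{(1+k'^2)^{3/2}},$$

which is affine in $k''$ with coefficients continuous in $(k,k')$. A sufficiently fine mollification of $k$ near $z_0$, patched in by a cutoff, therefore keeps $H\ge1$ and gives $K$. ∎

Apply the lemma with $\sigma=\eta/10$, and scale $K$ by $b=\eta/10$. Place a ball of radius $b$ at each vertex of $\Gamma$. Along each edge, attach from both endpoints a copy of the stalk $b(K\setminus\bar B_1)$, cut at the midpoint. Call the resulting closed set $\Omega$.

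Edges have length at least $10b$, so the two halves meet in their cylindrical parts. Stalks at a common vertex lie in cones of half-angle at most $2\sigma$, whose axes form an angle of at least $10\sigma$. By (G), pieces with no common vertex are at distance at least $8b$. Thus in every ball of some fixed deterministic radius, $\Omega$ is congruent to a piece of $bK$. In particular $H\ge1/b\ge\bar F+1$ on $\partial\Omega$.

It follows that there are deterministic $\rho_0\in(0,\eta/2)$ and $C_1$ such that $\rho=\operatorname{dist}(\cdot,\Omega)$ is smooth on $\{0<\rho<\rho_0\}$ and satisfies there

$$|D^2\rho|\le C_1,\qquad\Delta\rho\ge\bar F. \tag{3}$$

With $r=br_0/8$, we also have $\Gamma+\bar B_{4r}\subset\Omega\subset\{\rho<\rho_0\}\subset\mathcal N$.

### Step 3. The field

Let $\zeta$ be a radial mollifier supported in $\bar B_r$. For a constant $M$ to be chosen in Step 5, put

$$a=M\,\zeta*1_{\Gamma+\bar B_{2r}}.$$

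Then $a=M$ on $\Gamma+\bar B_r$ and $a=0$ outside $\Omega$. The construction of $a$ commutes with isometries, and $a(x)$ depends only on $\Pi\cap B_{5h}(x)$. This gives the stated properties of the law and the bounds on derivatives.

From now on, $u$ solves (1) with $u(x,0)=-x\cdot e$ and $0<F\le\bar F$.

### Step 4. The front is slow away from the graph

Choose a smooth $\psi\ge0$ on $(0,\infty)$ with $\psi(s)=-\log s$ for $s\le\rho_0/2$ and $\psi(s)=0$ for $s\ge3\rho_0/4$. Outside $\Omega$ define

$$U(x,t)=\psi(\rho(x))-x\cdot e+v_-t .$$

Consider first the region $\rho\le\rho_0/2$. There $\xi:=DU=-D\rho/\rho-e$ satisfies $1/(2\rho)\le|\xi|\le1+1/\rho$, and

$$D^2U=\frac{D\rho\otimes D\rho}{\rho^2}-\frac{D^2\rho}{\rho}.$$

Let $P$ be the orthogonal projection onto $\xi^\perp$. From $P\xi=0$ we get $PD\rho/\rho=-Pe$. Also $D^2\rho\,D\rho=0$. Hence, by (3),

$$\operatorname{tr}(PD^2U)+F|\xi|=|Pe|^2-\frac{\Delta\rho}{\rho}+\frac{e\cdot D^2\rho\,e}{\rho|\xi|^2}+F|\xi|\le1+4C_1\rho+\bar F .$$

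In the region $\rho\ge\rho_0/2$, both $DU$ and $D^2U$ are bounded by deterministic constants. Since $c=F$ outside $\Omega$, we can fix $v_-$, **independently of $M$**, $F$ and $e$, so that $U$ is a supersolution outside $\Omega$.

Truncate $U$ at the levels $\pm N$ and extend it by $N$ to $\Omega$. The result is continuous and locally constant near $\Omega\times[0,\infty)$, so it is a supersolution everywhere. By comparison, it dominates the same truncation of $u$. Letting $N\to\infty$ and rescaling gives

$$u^\varepsilon(x,t)\le v_-t-x\cdot e\qquad\text{for }x\notin\varepsilon\mathcal N. \tag{4}$$

### Step 5. The front is fast on the graph

Choose $M=\max\{2(d-1)/r,\ 5\sqrt d\,C_0v_+\}$. A ball of radius $r$ whose center moves in $\Gamma$ at speed at most $M/2$ is a subflow. So if $p'$ and $p$ are joined in $\Gamma$ by a path of length at most $Mt/2$, then (2) gives

$$u(\cdot,t)\ge-p'\cdot e-r\quad\text{on }\bar B_r(p).$$

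Let $\mathcal B=\bigcup_{z\in\mathcal C}\bar B_r(p_z)$. These balls are disjoint. By (P2), $1_{\varepsilon\mathcal B}$ converges weak-$*$ to $\beta=\vartheta|B_r|/\ell^d$, which does not depend on $M$.

Let $(x,t)$ lie in a compact subset of $\mathbb R^d\times(0,\infty)$, with $x\in\varepsilon\bar B_r(p_z)$ and $z\in\mathcal C$. By (P2), there is $z'\in\mathcal C$ with $\varepsilon p_{z'}=x-v_+te+o(1)$. By (P1), $p_{z'}$ and $p_z$ are joined in $\Gamma$ by a path of length at most

$$hC_0|z-z'|=\frac{2\sqrt d\,C_0v_+t+o(1)}{\varepsilon}\le\frac{Mt}{2\varepsilon}.$$

Hence, locally uniformly in $\mathbb R^d\times(0,\infty)$,

$$u^\varepsilon(x,t)\ge v_+t-x\cdot e-o(1)\qquad\text{for }x\in\varepsilon\mathcal B. \tag{5}$$

Since $\varepsilon S_{1/\varepsilon}=\{u^\varepsilon(\cdot,1)\ge0\}$, part (i) follows from (4), (5) and (P2).

For (ii), note that $0\le u^\varepsilon+x\cdot e\le(M+F)t$. So a limit $\bar u$ in measure is also a limit in $L^1_{\rm loc}$. The indicators of $\varepsilon\mathcal N^c$ and $\varepsilon\mathcal B$ converge weak-$*$ to positive constants. Thus (4) and (5) force $v_+t\le\bar u+x\cdot e\le v_-t$ almost everywhere, which is impossible. ∎

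## 4. Local comparison

The two results of this section are deterministic.

**Lemma 5.** *Given $\Lambda,r,T>0$, there is $R=R(\Lambda,r,T)$ with the following property. Let $\|c_i\|_{W^{1,\infty}}\le\Lambda$, with $c_1\le c_2$ on $B_R(x)$. On the time interval $[0,2T)$, let $A$ be a $c_1$-subflow and $O$ a $c_2$-superflow with*

$$(A_0\cap B_R(x))+B_r\subset O_0.$$

*If $t\le T$ and $x\in A_t$, then $x\in O_t$.*

*Proof.* Suppose there are counterexamples $c_i^k,A^k,O^k,t_k$ with $x=0$ and $R=k\to\infty$. Let $D^k$ be the complement of $O^k$. Pass to a subsequence along which $t_k\to t_*$ and $c_i^k\to c_i$ locally uniformly. We may also assume that $A_0^k$ and $D_0^k$ converge in the Kuratowski sense to closed, possibly empty, sets $X$ and $Y$. Then $c_1\le c_2$ everywhere and $\operatorname{dist}(X,Y)\ge r$.

Define closed sets $A$ and $D$ by $1_A=\limsup^*1_{A^k}$ and $1_D=\limsup^*1_{D^k}$. By stability, $A$ is a $c_2$-subflow and the complement of $D$ is a $c_2$-superflow.

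If $y\notin X$, a fixed ball around $y$ misses $A_0^k$ for all large $k$. Comparison with a shrinking ball shows that a fixed space-time neighborhood of $(y,0)$ misses $A^k$. Thus $A_0\subset X$, and likewise $D_0\subset Y$.

Now (2) gives $A\cap D=\emptyset$. This contradicts $(0,t_*)\in A\cap D$. ∎

We apply the lemma to moving translates. If $A$ is a $c$-subflow, then $(A_s+s\xi)_{0\le s<2T}$ is a subflow for the forcing

$$c^\xi(y)=\max_{0\le s\le2T}c(y-s\xi)+|\xi|. \tag{6}$$

**Corollary 6.** *Given $\Lambda,\delta>0$, there is $\kappa$ with the following property. Let $\|c\|_{W^{1,\infty}}\le\Lambda$, let $A$ be a $c$-subflow, and let $O$ be a $(c+\delta)$-superflow. If*

$$(A_0\cap B_{\kappa(t+1)}(x))+B_1\subset O_0$$

*and $x\in A_t$, then $x\in O_t$.*

*Proof.* Let $r=\min\{1,\delta/(2\Lambda+1)\}$ and $\kappa=R(\Lambda+\delta,r,1)+1$. For $|\xi|<r$, formula (6) shows that $A_s+s\xi$ is a $(c+\delta)$-subflow on $[0,2)$. So by Lemma 5, if $(A_0\cap B_\kappa(y))+B_r\subset O_0$ and $y\in A_1$, then $B_r(y)\subset O_1$.

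By induction,

$$(A_j\cap B_{\kappa(t+1-j)}(x))+B_r\subset O_j\qquad\text{for integers }0\le j\le t.$$

One more application of Lemma 5, starting at time $\lfloor t\rfloor$, finishes the proof. ∎

## 5. Proof of Theorem 2

Fix $c_0>0$ and consider $F\ge F_0+c_0$. Put $R_0=2(d-1)/c_0$, $c_1=F+\sup\Psi$, and

$$E_t^F(x)=\Phi_t^{a+F}(\bar B_{R_0}(x)).$$

Comparison with balls gives

$$\bar B_{R_0+c_0t/2}(x)\subset E_t^F(x)\subset\bar B_{R_0+c_1t}(x). \tag{7}$$

By (7) and the semigroup property, $E_t^F(x)$ increases with $t$. It can only shrink when points are added to $\Pi$.

### Step 1. Fingers leak in empty regions

**Lemma 7.** *Given $F$ and $\delta>0$, there are deterministic $R_1$ and $\tau$ such that, if $y\in E_t^F(x)$ and $\Pi\cap B_{R_1}(y)=\emptyset$, then $\bar B_{R_0}(y)\subset E^{F+\delta}_{t+\tau}(x)$.*

*Proof.* Let $c=a+F$, let $\Lambda$ bound $\|c\|_{W^{1,\infty}}$, and put $r=\min(1,\delta/\Lambda)$. A translate of $E^F(x)$ by a vector of length less than $r$ is a $(c+\delta)$-subflow. It starts inside $\bar B_{R_0+1}(x)\subset E^{F+\delta}_{2/c_0}(x)$. Therefore

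$$E_t^F(x)+B_r\subset E^{F+\delta}_{t+2/c_0}(x).$$

Let $w$ be the solution defining $E^{F+\delta}(x)$. For $T=R_0/\delta$, $|\xi|\le\delta$ and $\mu>0$, put

$$A_s=E^F_{t+s}(x)+s\xi,\qquad O_s=\{w(\cdot,t+2/c_0+s)>-\mu\}.$$

Then $A_0+B_r\subset O_0$ and $y+T\xi\in A_T$.

Take $R=R(\Lambda+\delta,r,T)$ and $R_1=R+3R_0+1$. Since $c$ is constant on $B_{R_1-1}(y)$, the forcing (6) satisfies $c^\xi\le c+\delta$ on $B_R(y+T\xi)$. Lemma 5 gives $y+T\xi\in O_T$. As $\mu$ and $\xi$ are arbitrary, the claim holds with $\tau=T+2/c_0$. ∎

### Step 2. Long fingers meet empty regions

Large empty regions are rare, and the front depends on the medium, so it could conceivably avoid all of them. The next lemma shows that this is unlikely.

**Lemma 8.** *Given $R_1$, there is $C=C(d,\lambda,R_1)$ with the following property. Let $E=E_t^F(x)$, $L\ge\sqrt d$ and $|x-y|>2L+R_0$. Then*

$$\mathbb P\Big(E\cap B_L(y)\ne\emptyset,\ \text{ and }\ \Pi\cap B_{R_1}(y')\ne\emptyset\ \text{ for all }y'\in E\cap B_{4L}(y)\Big)\le\frac CL .$$

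*Proof.* Fix an integer $K\ge2R_1+1$, and put $\ell=K\sqrt d+1$ and $p=e^{-\lambda K^d}$. For $z\in\mathbb Z^d$, let $q_z$ and $Q_z$ be the half-open cubes centered at $z$ with sides $1$ and $K$. Define

$$V_z=1_{\{\Pi\cap Q_z=\emptyset\}},\qquad J_z=1_{\{E\cap q_z\ne\emptyset\}},\qquad I_z=1_{\{\operatorname{dist}(E,Q_z)\le\ell\}}.$$

Let $Z=\mathbb Z^d\cap\bar B_{3L}(y)$ and $G=\{V_zJ_z=0\text{ for all }z\in Z\}$. With the weights $w_z=e^{-(|z-y|-2L)_+}$, put

$$N=\sum_{z\in Z}w_zJ_z,\qquad X=\sum_{z\in Z}w_z(p-V_z)I_z,\qquad Y=\sum_{z\in Z}w_zI_z.$$

On the event in the lemma, $G$ occurs. Moreover, by Lemma 3(b), $E$ meets $\partial B_s(y)$ for every $s\in[L,2L]$, so $N\ge e^{-\sqrt d}L/\sqrt d$. By Markov's inequality it suffices to prove $\mathbb E[N1_G]\le C$.

*Emptying a cube.* Fix $z\in Z$ and let $\Pi^z=\Pi\setminus Q_z$. By independence,

$$\mathbb E[V_z1_G]=p\,\mathbb P(\Pi^z\in G).$$

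All the variables $V$ and $J$ are nonincreasing in the configuration, and $V_z(\Pi^z)=1$. So $\Pi^z\in G$ implies both $\Pi\in G$ and $J_z(\Pi)=0$. Hence

$$p\,\mathbb E[J_z1_G]\le\mathbb E[(p-V_z)1_G].$$

*Cubes far from $E$ do not contribute.* Suppose $I_z=0$. By Lemma 3(a), changing $\Pi$ in $Q_z$ does not change $E$. It also does not change any $V_{z'}$ with $J_{z'}=1$, because such a cube $Q_{z'}$ is disjoint from $Q_z$. So $(1-I_z)1_G$ is a function of $\Pi^z$, and $\mathbb E[(p-V_z)(1-I_z)1_G]=0$. Summing over $z$ with the weights gives

$$p\,\mathbb E[N1_G]\le\mathbb E[X1_G]. \tag{8}$$

*Fluctuations of $X$.* Let $Z'$ be the part of $Z$ in one residue class modulo $K\mathbb Z^d$, and let $X',Y'$ be the corresponding partial sums. The cubes $Q_z$, $z\in Z'$, are disjoint. For $\gamma>0$ put

$$f_z=\frac{e^{\gamma w_z(p-V_z)}}{\mathbb E\,e^{\gamma w_z(p-V_z)}}.$$

By Hoeffding's lemma and $w_z\le1$, the denominator is at most $e^{\gamma^2w_z}$.

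For $W\subset Z'$, let $G_W$ be the event that $\{z\in Z':I_z=1\}=W$. By Lemma 3(a), this event does not depend on the configuration in $\bigcup_{z\in Z'\setminus W}Q_z$. Since the $f_z$ are independent with mean one,

$$\mathbb E\,e^{\gamma X'-\gamma^2Y'}\le\sum_W\mathbb E\Big[1_{G_W}\prod_{z\in W}f_z\Big]=\sum_W\mathbb E\Big[1_{G_W}\prod_{z\in Z'}f_z\Big]=1.$$

Using $s_+\le e^s$ and summing over the $K^d$ classes, we obtain

$$\mathbb E(X-\gamma Y)_+\le K^d/\gamma. \tag{9}$$

*Conclusion.* If $I_z=1$, there is $z'\in\mathbb Z^d$ with $J_{z'}=1$ and $|z-z'|\le2\ell$. If $z'\in Z$, then $w_z\le e^{2\ell}w_{z'}$. Otherwise $w_z\le e^{2\ell-L}$. Since $L^de^{-L}$ is bounded, it follows that $Y\le C_2(N+1)$ with $C_2=C_2(d,K)$.

Take $\gamma=p/(2C_2)$. Then (8) and (9) give

$$p\,\mathbb E[N1_G]\le\frac p2\,\mathbb E[(N+1)1_G]+\frac{K^d}\gamma .$$

Hence $\mathbb E[N1_G]\le C$. ∎

### Step 3. A shape theorem

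Define the covering time

$$T^F(x,y)=\min\{t:\bar B_{R_0}(y)\subset E_t^F(x)\}.$$

It is stationary, and it satisfies the triangle inequality by the semigroup property. By (7),

$$|x-y|/c_1\le T^F(x,y)\le2|x-y|/c_0,$$

so it is Lipschitz in both variables.

Every nonzero shift of $\Pi$ is ergodic. Kingman's subadditive theorem, isotropy and the Lipschitz bound therefore give a deterministic $\bar v(F)\in(0,\infty)$ with

$$T^F(0,y)=|y|/\bar v(F)+o(|y|)\quad\text{almost surely as }|y|\to\infty.$$

By (7), changing $R_0$ changes $T^F$ by a bounded amount. So $\bar v$ does not depend on $c_0$ and is defined on all of $(F_0,\infty)$. It is nondecreasing by comparison.

A standard argument makes the limit uniform in the base point. Fix $\eta\in(0,1)$, and call $x$ *typical* if

$$\big|T^F(x,y)-|x-y|/\bar v(F)\big|\le\eta|x-y|+m\quad\text{for all }y.$$

Choose $m$ so large that $0$ fails to be typical with probability less than $(\eta/2)^d$. By the ergodic theorem in $B_{2n}$, for large $n$ every point of $B_n$ is within $\eta n$ of a typical point. The Lipschitz bound then gives, almost surely,

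$$\sup_{x,y\in B_n}\big|T^F(x,y)-|x-y|/\bar v(F)\big|=o(n). \tag{10}$$

This controls the balls that the front covers. Lemmas 7 and 8 let us control every point that it reaches.

**Proposition 9.** *For each $F$, almost surely, the following holds for every $\eta>0$ and all large $n$. For all $x\in B_n$ and $t\in[0,n]$,*

$$B_{\bar v(F)t-\eta n}(x)\subset E_t^F(x)\subset B_{\bar v(F+)t+\eta n}(x).$$

*Proof.* The first inclusion follows from (10).

For the second, fix $\delta>0$ and a small $\eta>0$, and put $w=\bar v(F+\delta)$. Let $n=2^k$ and $L=\eta n$. Let $x$ range over an $L$-net of $B_n$, let $t$ range over the multiples of $L$ in $[0,2n]$, and let $y$ range over an $L/2$-net of $B_{(2+2c_1)n}$. The nets can be chosen so that the number of triples is bounded independently of $k$.

Apply Lemma 8, with $R_1$ from Lemma 7, to the triples with $|x-y|>3L$. The bounds $C/L$ are summable in $k$. So almost surely none of these events occurs for large $k$.

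Suppose that $E_t^F(x)$ meets $B_L(y)$ for such a triple. Then Lemma 7 gives $y'\in B_{4L}(y)$ with $T^{F+\delta}(x,y')\le t+\tau$. By (10) for $F+\delta$, we get $|x-y'|\le wt+o(n)$. By (7), the balls $B_L(y)$ over the whole net cover $E_t^F(x)$. Therefore

$$E_t^F(x)\subset B_{wt+6L}(x)$$

for all $x$ and $t$ in the nets.

Now take arbitrary $x\in B_n$ and $t\le n$. By (7), $E_t^F(x)\subset E_{t'}^F(x')$ for net points with $|x-x'|\le L$ and $t'\le t+(1+2/c_0)L$. Hence $E_t^F(x)\subset B_{wt+C\eta n}(x)$.

For general $n$, round up to a power of $2$. Finally let $\eta$ and $\delta$ tend to $0$ along sequences. ∎

### Step 4. General initial data

Put $E_t^{F,\varepsilon}(x)=\varepsilon E^F_{t/\varepsilon}(x/\varepsilon)$. Proposition 9 says that, locally uniformly in $(x,t)$,

$$B_{\bar v(F)t-o(1)}(x)\subset E_t^{F,\varepsilon}(x)\subset B_{\bar v(F+)t+o(1)}(x). \tag{11}$$

By (2), we have $u^\varepsilon(\cdot,t)\ge\min_{\bar B_{\varepsilon R_0}(y)}g$ on $E_t^{F,\varepsilon}(y)$, and this set always contains $y$. Together with (11), this proves the lower bound in Theorem 2.

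For the upper bound, fix a continuity point $F'>F$ of $\bar v$ and put $w=\bar v(F')$. Let $\kappa$ be given by Corollary 6 with $\delta=F'-F$. For $\alpha\in\mathbb R$ put $A_t^\varepsilon=\{u^\varepsilon(\cdot,t)\ge\alpha\}$.

**Claim.** *Fix $x_0$, $h>0$ and $R>2\kappa h$. For all small $\varepsilon$, all $s\ge0$ and all $h'\in[0,h]$,*

$$A_s^\varepsilon\cap B_R(x_0)=\emptyset\quad\Longrightarrow\quad A^\varepsilon_{s+h'}\cap B_{R-wh-18\kappa^2h^2/R}(x_0)=\emptyset .$$

To prove it, let $\varepsilon\le h$ and $x\in A^\varepsilon_{s+h'}\cap B_R(x_0)$. Put $Z=A_s^\varepsilon\cap B_{2\kappa h}(x)$. The rescaled Corollary 6, with $O=\emptyset$, shows that $Z\ne\emptyset$. Hence $|x-x_0|>R-2\kappa h$.

Let $e=(x-x_0)/|x-x_0|$ and $y=x_0+2Re$. For $z\in Z$ we have $|z-x_0|\ge R$ and $|z-x_0-Re|\le4\kappa h$. The parallelogram law gives

$$|z-y|^2=2R^2+2|z-x_0-Re|^2-|z-x_0|^2\le R^2+32\kappa^2h^2 .$$

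So $|z-y|\le R+16\kappa^2h^2/R$.

Put $\sigma=(R+17\kappa^2h^2/R)/w$. By (11) for $F'$, we have $Z+B_\varepsilon\subset E_\sigma^{F',\varepsilon}(y)$ for small $\varepsilon$. The threshold for $\varepsilon$ is uniform, because $y$ stays in a bounded set.

Apply Corollary 6 to the open superlevel sets whose intersection is $E^{F',\varepsilon}(y)$, and then use (11) again. This gives

$$x\in E^{F',\varepsilon}_{\sigma+h'}(y)\subset B_{R+wh+18\kappa^2h^2/R}(y).$$

Since $|x-y|=2R-|x-x_0|$, the claim follows.

Now fix $(x_0,t_0)$, $t>t_0$ and $\eta>0$, and let $\alpha>\max_{\bar B_{wt+2\eta}(x_0)}g$. Apply the claim $m$ times with $h=t/m$, starting from $R=wt+2\eta$. Choose $m$ so large that $2\kappa h<\eta$ and $18\kappa^2t^2/(m\eta)\le\eta$. Then all the radii remain at least $\eta$. Hence $u^\varepsilon<\alpha$ on $B_\eta(x_0)\times[0,t]$ for small $\varepsilon$.

Let $\alpha$ decrease to its lower bound, and then let $\eta\downarrow0$ and $t\downarrow t_0$. We obtain

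$$\limsup_{(x',t',\varepsilon)\to(x_0,t_0,0)}u^\varepsilon(x',t')\le\max_{|y-x_0|\le\bar v(F')t_0}g(y).$$

Letting $F'\downarrow F$ along a sequence of continuity points proves the upper bound.

The monotone function $\bar v$ satisfies $\bar v(F+)=\bar v(F)$ outside a countable set. For such $F$ the two bounds coincide with the Hopf–Lax formula for $\bar u$. Equality of the half-relaxed limits gives locally uniform convergence. ∎

## References

[AC] S. Armstrong, P. Cardaliaguet, *Stochastic homogenization of quasilinear Hamilton–Jacobi equations and geometric motions*, J. Eur. Math. Soc. 20 (2018).

[AKN] M. Aizenman, H. Kesten, C. M. Newman, *Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation*, Comm. Math. Phys. 111 (1987).

[AP] P. Antal, A. Pisztora, *On the chemical distance for supercritical Bernoulli percolation*, Ann. Probab. 24 (1996).

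[BHH] R. Buzano, R. Haslhofer, O. Hershkovits, *The moduli space of two-convex embedded spheres*, J. Differential Geom. 118 (2021).

[BSS] G. Barles, H. M. Soner, P. E. Souganidis, *Front propagation and phase field theory*, SIAM J. Control Optim. 31 (1993).

[CM] L. A. Caffarelli, R. Monneau, *Counter-example in three dimension and homogenization of geometric motions in two dimension*, Arch. Ration. Mech. Anal. 212 (2014).

[Fe] W. M. Feldman, *Mean curvature flow with positive random forcing in 2-d*, arXiv:1911.00488.

[FI1] J. Fischer, J. Ingmanns, *Quantitative homogenization of forced geometric motions through random fields of obstacles*, arXiv:2603.12179.

[FI2] J. Fischer, J. Ingmanns, *A sufficient criterion for ballistic behavior of forced geometric motions in random environments*, arXiv:2611.32724.

[GGIS] Y. Giga, S. Goto, H. Ishii, M.-H. Sato, *Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains*, Indiana Univ. Math. J. 40 (1991).

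[Gi] Y. Giga, *Surface Evolution Equations: A Level Set Approach*, Birkhäuser, 2006.

[GK] H. Gao, I. Kim, *Head and tail speeds of mean curvature flow with forcing*, arXiv:1809.09343.

[LM] H. B. Lawson, M.-L. Michelsohn, *Embedding and surrounding with positive mean curvature*, Invent. Math. 77 (1984).

[LS] P.-L. Lions, P. E. Souganidis, *Homogenization of degenerate second-order PDE in periodic and almost periodic environments and applications*, Ann. Inst. H. Poincaré Anal. Non Linéaire 22 (2005).

[LSS] T. M. Liggett, R. H. Schonmann, A. M. Stacey, *Domination by product measures*, Ann. Probab. 25 (1997).

[LZ] J. Lin, A. Zlatoš, *Stochastic homogenization for reaction–diffusion equations*, Arch. Ration. Mech. Anal. 232 (2019).

[MMTXY] H. Mitake, C. Mooney, H. V. Tran, J. Xin, Y. Yu, *Bifurcation of homogenization and nonhomogenization of the curvature G-equation with shear flows*, arXiv:2303.16304.
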